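\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=25mm]{geometry}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\sgn}{sgn}
\def\R{\mathbb{R}} \def\C{\mathbb{C}} \def\Z{\mathbb{Z}}
\def\N{\mathbb{N}} \def\Q{\mathbb{Q}}
\def\rr{\mathbf{r}} \def\zz{\mathbf{z}} \def\uu{\mathbf{u}}
\def\vv{\mathbf{v}} \def\sv{\mathbf{s}} \def\ze{\boldsymbol{\zeta}}
\def\A{\mathcal{A}} \def\B{\mathcal{B}} \def\E{\mathcal{E}}
\def\K{\mathcal{K}} \def\M{\mathcal{M}} \def\NN{\mathcal{N}}
\def\RR{\mathcal{R}} \def\HH{\mathbb{H}}
\def\nr{\langle \rr \rangle} \def\ee{\varepsilon}
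\def\Xb{\overline{X}} \def\ab{\bar a}

\begin{document}

\title[Expansions valid in every regime]{Asymptotics of multivariate sequences: expansions valid in every regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F=\sum a_\rr \zz^\rr$ be a rational or algebraic function of any number of variables. We show that its coefficients have full asymptotic expansions that hold however $\rr$ tends to infinity. The indices fall into finitely many regions. On each of them $a_\rr$ is a finite sum of exponentials $\ze(\rr)^{-\rr}$, with $\ze$ algebraic, multiplied by power-logarithmic expansions in algebraic scaling variables. The error can be made smaller than any power of $|\rr|$ relative to the neighboring coefficients and, for transfer-matrix series with positive weights, relative to $a_\rr$ itself. Nothing is assumed about the singular variety, the signs or the direction. We also prove a Skolem--Mahler--Lech theorem in several variables: the vanishing coefficients form a semilinear set, up to a set of density zero.
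\end{abstract}

\maketitle

\section{Introduction}

The coefficients of a rational function of one variable are described by a single formula. For large $r$, the number $a_r$ is a finite sum of terms $\zeta^{-r}p(r)$ with $p$ a polynomial. For an algebraic function the polynomials are replaced by asymptotic series in fractional powers of $r$; see \citet{FS}. In both cases one knows the shape of the answer before computing anything.

No such statement has been available for a generating function
$$F(\zz)=\sum_\rr a_\rr \zz^\rr=\sum a_{r_1,\ldots,r_d}\,z_1^{r_1}\cdots z_d^{r_d}$$
in several variables. The index may now go to infinity along a ray, or close to a ray at which the behavior changes, or with coordinates that grow at unrelated rates. \citet{PW1} showed how to obtain expansions from the Cauchy integral near a smooth minimal point of the singular variety. Their estimates are uniform on compact sets of directions over which the local geometry does not change. The first open problem in Section~7 of their paper is to patch such estimates into one that holds however $\rr\to\infty$. This requires bands around the exceptional directions, a description of the coefficients inside the bands, and enough overlap that no index is left out.

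The theory has since been extended to multiple points \citep{PW2}, to cone points \citep{BP}, and to points that are not minimal \citep{DHP,BMP1}; the book of \citet{PWM} gives an account. Less is known about transitions. \citet{BFSS} analyze coalescing saddles. \citet{Ll1} gives uniform formulae at smooth points in two variables, and \citet{Ll2} treats products of large powers uniformly in the exponents. \citet{BMP2} describe a window around a non-generic direction when the poles lie on hyperplanes. Each of these works deals with particular kinds of degeneration. One cannot hope to go through all kinds in turn, because singularities have moduli and because the relevant points may leave every compact subset of $(\C^*)^d$ as the direction varies.

The present paper shows that for rational and algebraic functions the patching can always be done, with finitely many pieces. Here is an outline of the method.
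\begin{quote}
(1) Cut the domain of the Cauchy integrand into cells, depending algebraically on $\rr$, on which the modulus of the integrand is monotone. The lowest chain of integration is then a sum of cells.

(2) Show by duality that on this chain the integrand exceeds the coefficients near $\rr$ by at most a power of $|\rr|$.

(3) Integrate over the cells one variable at a time, within a class of functions that have full expansions in all the parameters jointly.
\end{quote}

The result differs from earlier ones in three ways. First, there are no geometric hypotheses. The singular variety is arbitrary, the coefficients may have mixed signs, and there may be critical points at infinity. Second, every index is covered, including those near the boundary of the support and those at which several scales interact. Third, the error is measured against the true size of the coefficients, so the expansions remain informative when the numerator or the topology cancels the expected main term. The price of this generality is that the result is a structure theorem. It says what form the answer takes and that finitely many cases suffice, but we give no algorithm for finding them.

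The proof also gives information about which coefficients vanish. In positive characteristic the zero set is automatic, by a theorem of \citet{AB}. In characteristic zero, \citet{ABC} remark that little is known or even conjectured in several variables. We show that the zero set is semilinear up to density zero.

Several ideas are taken from elsewhere. Describing multiscale asymptotics by smooth functions on manifolds with corners follows \citet{Mel}, and Lemma~\ref{lem:push} is a form of the singular asymptotics lemma of \citet{BS}. The use of a preparation theorem to integrate one variable at a time goes back to Lion and Rolin. It was applied to oscillating integrals by \citet{CCMRS}, whose stability theorem is the closest relative of our Theorem~\ref{th:int}. We need in addition large real exponents and joint expansions in all parameters. The recurrences in Section~\ref{ss:rec} belong to the theory of \citet{LS}, and we derive them with the logarithmic complexes of \citet{Del} and \citet{EV}. Szemer\'edi's theorem was applied to the zeros of recurrent sequences in one variable by \citet{Bez} and \citet{Met}. Finally, the main theorem is similar in spirit to the resolution of turning points of differential systems by \citet{Ked} and \citet{Moc}, which we do not use.

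Section~\ref{ss:notation} fixes notation, and Section~\ref{ss:results} states the results and gives examples. Steps (1) and (2) are carried out in Section~\ref{ss:proofs}, and step (3) in Section~\ref{ss:osc}. Section~\ref{ss:classify} treats positive weights and small coefficients. The last section lists some open questions.

\section{Notation and preliminaries}\label{ss:notation}

\subsection{Notation}

We write $\nr=2+|\rr|$. The letter $C$ denotes positive constants that do not depend on $\rr$, and $f\asymp g$ means $g/C\le f\le Cg$. Moduli and logarithms of vectors in $(\C^*)^d$ are taken coordinatewise. Homology has complex coefficients. Densities of sets of lattice points are computed in the boxes $[-N,N]^d$.

\begin{definition}
A \emph{Cauchy array} is an array of the form
$$a_\rr=\int_\gamma \zz^{-\rr}\omega\qquad(\rr\in\Z^d).$$
Here $\gamma$ is a compact $n$-cycle in a smooth affine complex variety $X$ of pure dimension $n\ge1$, the $z_j$ are nowhere vanishing regular functions on $X$, and $\omega$ is a regular $n$-form.
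\end{definition}

By Cauchy's formula, the coefficients of any convergent Laurent expansion of a rational function form a Cauchy array, with $X$ the complement of the poles in $(\C^*)^d$. So do the coefficients of an algebraic power series. Indeed, such a series is a regular function on an affine \'etale neighborhood of the origin, and a small torus lifts to this neighborhood. The restriction of a Cauchy array to a coset of a subgroup of $\Z^d$ is again a Cauchy array, so diagonals are included.

A \emph{block} is the intersection of such a coset with a rational convex polyhedron, provided that it has positive density in the coset. The vectors of the subgroup are called \emph{parallel} to the block.

\subsection{Semialgebraic geometry}

We use cell decomposition, triangulation and Hardt's triviality theorem as found in \citet{BCR}. Semialgebraic functions need not be continuous, and they may be complex valued unless the context requires otherwise. On a semialgebraic set we consider three algebras of functions.
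\begin{itemize}
\item $\B$ consists of the functions $B\circ w$, where $w$ is a bounded semialgebraic map to some $\R^j$ and $B\in C^\infty(\R^j)$.
\item $\A_0$ is generated by $\B$ and the semialgebraic functions.
\item $\A$ is generated by $\A_0$ and the logarithms of positive semialgebraic functions.
\end{itemize}
All three are preserved by semialgebraic substitutions, and membership may be checked on the parts of a finite semialgebraic partition. A smooth function of members of $\B$ is in $\B$. The algebra $\B$ contains $\log g$ when $g\asymp1$ is semialgebraic. It also contains $\Arg\zeta$ when $\zeta$ is semialgebraic and nonzero, since this is piecewise a smooth function of $\zeta/|\zeta|$.

Call a function on $(0,1)^e$ \emph{monomial} if it is zero or equals $\uu^\alpha U(\uu)$, with $\alpha\in\Z^e$ and $U$ analytic and nonvanishing near $[0,1]^e$. A \emph{chart} is an injective semialgebraic map $\pi$ from $(0,1)^e$ to a Euclidean space, all of whose coordinates are monomial. The next lemma is a standard consequence of Hironaka's theorem.

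\begin{lemma}\label{lem:rect}
Given finitely many real semialgebraic functions on a set $S$, one can write $S$ as a finite union of images of charts in which all the functions are monomial.
\end{lemma}

\begin{proof}
Passing to the graph, we may suppose that the functions are coordinates. We may also suppose that the Zariski closure of $S$ is irreducible. Consider the coordinates and the polynomials defining $S$, omitting those that vanish identically on $S$. Resolve the projective closure of $S$ so that their zeros, the points at infinity and the exceptional locus form a divisor with simple normal crossings. Cover the real points by finitely many Nash coordinate cubes adapted to this divisor. Each open orthant of a cube maps injectively into $S$ or into its complement, and orthants of the first kind give charts. The rest of $S$ has smaller dimension, so we may use induction.
\end{proof}

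\begin{lemma}\label{lem:div}
If $f\in\A_0$ and $|f|\le C(1+|\log g|)$ for a positive semialgebraic function $g$, then $f\in\B$. In particular $f$ is bounded.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:rect} to $g$ and to the functions from which $f$ is built. A bounded monomial function is analytic on the closed cube. Hence in each chart $f=(u_1\cdots u_e)^{-j}B(\uu)$ with $B$ smooth on $[0,1]^e$, and $|f|\le C(1+\sum|\log u_i|)$. The bound forces $B$ to vanish to order $j$ on each face $u_i=0$. So $f$ is a smooth function of the bounded semialgebraic map $\uu=\pi^{-1}$.
\end{proof}

We also need the preparation theorem of \citet{Par} and \citet{LR}, in the semialgebraic form due to \citet{Mil}.

\begin{theorem}[Preparation]\label{th:prep}
Let $f_1,\ldots,f_l$ be real semialgebraic functions on a set of points $(x,y')\in\R^N\times\R$ with bounded fibers over $\R^N$. The set has a finite semialgebraic partition into graphs over $\R^N$ and bands of the form
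$$y'=\xi(x)\pm y^j,\qquad y_-(x)<y<y_+(x).$$
Here $j\ge1$ is an integer, $\xi$ and $y_\pm$ are semialgebraic, and either $y_-\equiv0$ or $y_->0$. On each band
$$f_i=c_i(x)\,y^{\mu_i}\,U_i\bigl(w(x),y_-/y,y/y_+\bigr),$$
where $\mu_i\in\Z$, $c_i$ is semialgebraic, $w$ is a bounded semialgebraic map, and $U_i$ is smooth and positive on the closure of the range of its arguments.
\end{theorem}

If $f_i$ is bounded, then it is itself a smooth function of such arguments, after enlarging $w$. For example, when $\mu_i>0$ we write $c_iy^{\mu_i}=(c_iy_+^{\mu_i})(y/y_+)^{\mu_i}$, and the first factor is bounded. Consequently, once the ingredients of a function $A\in\A$ have been prepared, $A$ is on each band a finite sum of functions
\begin{equation}\label{eq:prepared}
c(x)\,y^\mu(\log y)^p\,B\bigl(w(x),y_-/y,y/y_+\bigr),\qquad c\in\A,\quad \mu\in\Z,\quad B\in C^\infty .
\end{equation}

\subsection{Regions and normal forms}

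A \emph{height function} on a semialgebraic subset of $\R^d\times\R^N$, whose first coordinates are $\rr$, is a function $\log g-\rr\cdot\log\ze$ with $g,\zeta_1,\ldots,\zeta_d$ positive and semialgebraic. A \emph{region} is a subset of $\Z^d$ defined by finitely many congruences, semialgebraic conditions, and sign conditions on height functions of $\rr$. Conditions of the last kind say that one exponential dominates another.

\begin{definition}
A \emph{normal form} for an array on a region $R$ consists of a chart $\pi:(0,1)^e\to\R^d$ whose image contains $R$, and an identity
\begin{equation}\label{eq:normal}
a_\rr=\sum_{j=1}^J \ze_j(\rr)^{-\rr}\,\uu^{\alpha_j}(\log\uu)^{p_j}B_j(\uu)\qquad(\rr\in R,\ \uu=\pi^{-1}(\rr)).
\end{equation}
Here $J\ge0$, the $\ze_j$ are semialgebraic maps to $(\C^*)^d$, $\alpha_j\in\Z^e$, $p_j\in\N^e$, and $B_j$ is smooth on the \emph{closed} cube $[0,1]^e$.
\end{definition}

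The $u_i$ are the scaling variables of the region. There are at most $d$ of them, and their product tends to zero when $\rr\to\infty$. Let $T_i$ replace a function by its Taylor polynomial of degree less than $L$ in $u_i$ at $u_i=0$, and put $B^{[L]}=B-\prod_i(1-T_i)B$. Taylor's theorem gives
\begin{equation}\label{eq:taylor}
B-B^{[L]}=O\bigl((u_1\cdots u_e)^L\bigr).
\end{equation}
The function $B^{[L]}$ is a finite sum of monomials multiplied by derivatives of $B$ restricted to proper faces of the cube. These restrictions depend on fewer than $d$ variables. They are the transition functions, of which the error function and the Airy function are familiar instances. We write $a_\rr^{[L]}$ for the \emph{truncation} of \eqref{eq:normal} obtained by replacing each $B_j$ by $B_j^{[L]}$.

\section{Statement of results, with examples}\label{ss:results}

We begin with the combinatorial case, in which the statement is simplest. Give each edge of a finite directed graph a weight $c\,\zz^{\vv}$ with $c>0$ and $\vv\in\N^d\setminus\{0\}$. A \emph{positive transfer-matrix series} is the total weight of the walks from a given set of vertices to another. Generating functions of regular languages and of lattice paths with a finite set of steps in $\N^d$ are of this kind.

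\begin{theorem}\label{th:pos}
Let $\sum a_\rr\zz^\rr$ be a positive transfer-matrix series. Then $\N^d$ is a finite union of regions, each carrying a normal form with the following property. For every $K$ there are $L$ and $C_K$ such that
$$\bigl|a_\rr-a_\rr^{[L]}\bigr|\le C_K\nr^{-K}a_\rr$$
at every point of the region.
\end{theorem}

The next two examples are classical. They are included to show what normal forms look like.

\begin{example}[Lattice paths]
Let $F=1/(1-z-w)$. On the region $1<s<r$ put $u_1=s^{-1/2}$, $u_2=s/r$ and $\ze=(r,s)/(r+s)$. Stirling's series says that $a_{r,s}=\zeta_1^{-r}\zeta_2^{-s}u_1B(u_1,u_2)$ with $B$ smooth on the closed square. The face $u_1=0$ carries the expansion in a fixed direction, the face $u_2=0$ carries the expansion for fixed $s$, and the corner joins them.
\end{example}

\begin{example}[A double point]
Pemantle and Wilson illustrate their problem with a double point that governs the slopes between $1/2$ and $2$. One such function is $F=1/(H_{1/3}H_{2/3})$, where $H_p=1-pz-(1-p)w$. From $F=3\int_{1/3}^{2/3}H_p^{-2}\,dp$ we get
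$$a_{r,s}=3\,\frac{(r+s+1)!}{r!\,s!}\int_{1/3}^{2/3}p^r(1-p)^s\,dp .$$
When $x=(s-2r)/\sqrt r$ is bounded, the scaling variables are $x$ and $r^{-1/2}$, and the leading term is $\frac32\erfc(x/\sqrt{12})$. On the adjoining region $\sqrt r<s-2r<r$ they are $u_1=(s-2r)/r$ and $u_2=1/x$. Laplace's method gives
$$a_{r,s}=\Bigl(\frac{3r}{r+s}\Bigr)^{-r}\Bigl(\frac{3s}{2(r+s)}\Bigr)^{-s}u_2\,B(u_1,u_2).$$
Here $u_2=0$ gives the smooth point expansion, while $u_2B(0,u_2)=\frac32e^{x^2/12}\erfc(x/\sqrt{12})$.
\end{example}

When the signs are mixed, a single coefficient may vanish by accident, and we measure errors against a fixed finite set of its neighbors. The following is the main theorem.

\begin{theorem}\label{th:main}
Let $\{a_\rr\}$ be a Cauchy array, for instance the coefficients of a rational or algebraic generating function. Then $\Z^d$ is a finite union of blocks $P$ with the following properties. There is a finite set $V\ni0$ of vectors parallel to $P$ such that
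$$\ab_\rr:=\max_{\vv\in V}|a_{\rr+\vv}|$$
vanishes either everywhere or nowhere on $P$. Moreover $P$ is a finite union of regions, on each of which $a_\rr$ has a normal form \eqref{eq:normal} with
\begin{equation}\label{eq:sharp}
\bigl|\ze_j(\rr)^{-\rr}\bigr|\le\nr^C\,\ab_\rr\qquad\text{for all } j .
\end{equation}
\end{theorem}

Inequality \eqref{eq:sharp} is essential. Without it one could use an exponential that is too large, and hide the whole array in a function $B$ whose Taylor series is zero.

\begin{corollary}\label{cor:uniform}
On each region, for every $K$ there are $L$ and $C_K$ such that
$$\bigl|a_\rr-a_\rr^{[L]}\bigr|\le C_K\nr^{-K}\ab_\rr .$$
\end{corollary}

\begin{proof}
Both $\nr$ and $\uu^{\alpha_j}(\log\uu)^{p_j}$ are $O((u_1\cdots u_e)^{-C})$. Now use \eqref{eq:taylor} and \eqref{eq:sharp}.
\end{proof}

The next result shows that $a_\rr\sim a_\rr^{[L]}$ outside a set whose density is as small as we please, once $L$ is large and the blocks on which the array vanishes are set aside.

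\begin{theorem}\label{th:density}
The blocks and the sets $V$ in Theorem~\ref{th:main} can be chosen so that the upper density in $P$ of
$$\{\rr\in P:\ |a_\rr|<\nr^{-K}\ab_\rr\}$$
tends to zero as $K\to\infty$.
\end{theorem}

Recall that a subset of $\N^d$ is \emph{semilinear} if it is a finite union of sets defined by linear inequalities and congruences with integer coefficients.

\begin{corollary}[Skolem--Mahler--Lech in several variables]\label{cor:sml}
Let $\sum a_\rr\zz^\rr$ be a rational or algebraic power series over a field of characteristic zero. Then $\{\rr\in\N^d:a_\rr=0\}$ is the union of a semilinear set and a set of density zero.
\end{corollary}

\begin{proof}
The series is defined over a finitely generated field, which embeds in $\C$. On a block where $\ab_\rr>0$, the zeros lie in the set of Theorem~\ref{th:density} for every $K$. On the other blocks the array vanishes.
\end{proof}

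\begin{example}[Diophantine sets]
Every polynomial in $\rr$ is the coefficient array of a rational function. Taking $a_{r,s}=r^2-2s^2-1$ shows that the set of density zero cannot be omitted.
\end{example}

We record one more consequence. It applies to sequences such as $a_{t,t^2}$, which in general satisfy no linear recurrence with polynomial coefficients.

\begin{corollary}
Let $\rr(t)$ be a polynomial map from $\N$ to $\Z^d$. There is an integer $q\ge1$ such that, for large $t$ in each residue class modulo $q$,
$$a_{\rr(t)}=\sum_j t^{Q_j(t)}\exp\bigl(P_j(t^{1/q})\bigr)f_j(t),\qquad Q_j\in\Q[t],\quad P_j\in\C[t].$$
Each $f_j$ has a full asymptotic expansion in the functions $t^{-i/q}(\log t)^p$ with $p$ bounded, and the factor multiplying it is $O(t^C\ab_{\rr(t)})$.
\end{corollary}

\begin{proof}
For large $t$, a semialgebraic function of $t$ is a convergent Puiseux series. A height function therefore becomes $f(t)+g(t)\log t$ with $f$ and $g$ Puiseux series, and its sign is eventually constant. So each residue class eventually stays in one region. Substitute the Puiseux series for $\ze_j$ and $\uu$ in \eqref{eq:normal}.
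\end{proof}

\section{Proofs of main results}\label{ss:proofs}

In this section we prove Theorem~\ref{th:main}, assuming the result on integrals proved in Section~\ref{ss:osc}. By Lemma~\ref{lem:rect} it is enough to find, on each region, a formula
\begin{equation}\label{eq:weak}
a_\rr=\sum_j\ze_j(\rr)^{-\rr}A_j(\rr),\qquad A_j\in\A,
\end{equation}
that satisfies \eqref{eq:sharp}. We use induction on $d$, the case $d=0$ being trivial. The lattice points of a rational hyperplane can be parametrized by $\rr'\in\Z^{d-1}$ so that $\rr'$ is an integer linear function of $\rr$. The restricted array is a Cauchy array, and a formula \eqref{eq:weak} in $\rr'$ is also one in $\rr$. We may therefore discard finitely many rational hyperplanes.

Choose a smooth projective variety $\Xb\supset X$ such that $D=\Xb\setminus X$ is a divisor with simple normal crossings and components $D_i$. Embed $\Xb$ in some $\R^N$ as a real algebraic submanifold of diameter at most $1$, and let $\delta$ be the distance to $D$. Fix an integer $m\ge0$ with $|\omega|\le C\delta^{2-m}$, and define a height function on $\R^d\times X$ by
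$$h_\rr=-\rr\cdot\log|\zz|-m\log\delta .$$
Then
\begin{equation}\label{eq:size}
|\zz|^{-\rr}\le e^{h_\rr},\qquad |\zz|^{-\rr}|\omega|\le Ce^{h_\rr}\delta^2 .
\end{equation}

\subsection{Cells on which the height is monotone}

\begin{lemma}\label{lem:cells}
Let $h$ be a height function on a set $S\subset\R^d\times\R^N$ with bounded fibers. Then $S$ has a finite semialgebraic partition whose parts $\sigma$ have the following properties.
\begin{enumerate}
\item The nonempty fibers $\sigma_\rr$ are open cells on which $h$ is continuous. A fixed coordinate projection maps them homeomorphically onto open subsets of some $\R^j$.
\item The function $h_\sigma(\rr):=\sup_{\sigma_\rr}h$ is either a height function or identically $+\infty$.
\item If $c<h_\sigma(\rr)$, then $H^*_c(\sigma_\rr\cap\{h\le c\})=0$, where $H^*_c$ is cohomology with compact supports.
\end{enumerate}
\end{lemma}

\begin{proof}
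We use induction on $N$, the case $N=0$ being clear. Let $y$ be the last coordinate and $x$ the others. The derivative $\partial h/\partial y$ is semialgebraic. Take a cell decomposition such that $h$ is continuous on each cell, and $\partial h/\partial y$ exists and has constant sign on each cell that is not a graph over $x$. A graph is identified with its base, to which the inductive hypothesis applies.

On any other cell, $h^+(x)=\sup_y h(x,y)$ is the limit of $h$ at one end of the fiber. Apply Theorem~\ref{th:prep} to the data defining $h$. In the coordinate of the band adjoining that end, $h=\ell(\rr)\log y+h'$, where $\ell$ is affine and $h'$ is a height function whose data have finite positive limits. The limit of $h$ is therefore a height function, unless the end is $y=0$ and $\ell(\rr)\ne0$, in which case it is $+\infty$. Split the base accordingly. Partition the first part by applying the inductive hypothesis to $h^+$, and the second by applying it to the zero function. We take as parts $\sigma$ the portions of the original cell lying over the resulting sets $\sigma'$.

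Properties (1) and (2) are clear. For (3), let $Z=\sigma_\rr\cap\{h\le c\}$, and let $Z_1$ be its closed subset lying over $Z'=\sigma'_\rr\cap\{h^+\le c\}$. Then $Z_1\cong Z'\times\R$, and $Z'$ is empty or has $H^*_c(Z')=0$ by induction. By monotonicity, each fiber of $Z\setminus Z_1\to\sigma'_\rr$ is empty or a half-open interval. These have no cohomology with compact supports, so the Leray spectral sequence gives $H_c^*(Z\setminus Z_1)=0$. Hence $H_c^*(Z)=0$.
\end{proof}

We orient the cells by the projections in (1). Borel--Moore homology is denoted by $H^{BM}_*$.

\begin{lemma}\label{lem:complex}
Let $h$ be $h_\rr$ or $-h_\rr$, and let $\mathcal S$ be a finite collection of semialgebraic subsets of $X$. There is a finite semialgebraic partition of $\R^d$, and for each part $Q$ a partition of $Q\times X$ into sets $\sigma$ as in Lemma~\ref{lem:cells}, such that the following hold for $\rr,\rr'\in Q$.
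\begin{enumerate}
\item Each member of $\mathcal S$ is a union of cells $\sigma_\rr$, and the frontier in $X$ of each cell is a union of cells of lower dimension.
\item There is an isotopy of $\Xb$, starting at the identity and preserving each $D_i$ and each member of $\mathcal S$, that carries each oriented cell $\sigma_\rr$ to $\sigma_{\rr'}$.
\item For each real $c$, the cells with $h_\sigma(\rr)\le c$ form a closed subcomplex, whose cellular homology maps isomorphically to $H^{BM}_*(\{h\le c\})$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct the cells in decreasing order of dimension, starting with $X^{2n}=\R^d\times X$ and the list $\mathcal S$. Suppose we have a semialgebraic family $X^j$ of closed subsets of $X$ of dimension at most $j$, and a finite list of subfamilies. Add to the list the family of points at which $X^j_\rr$ is not a $C^1$ manifold of dimension $j$. Apply Lemma~\ref{lem:cells} to each atom of the Boolean algebra that the list generates in $X^j$. The cells of dimension $j$ lie in the manifold part, so they are open in $X^j_\rr$ by invariance of domain. Keep these cells, let $X^{j-1}$ be their complement, and add their frontiers to the list. This gives (1).

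Apply Hardt's theorem to $\R^d\times\Xb\to\R^d$ and to all the sets in question, and take the parts $Q$ connected. A path from $\rr$ to $\rr'$ gives the isotopy in (2). Orientations are preserved by continuity.

The subcomplex in (3) is closed because $h$ is continuous, and its cellular homology is its Borel--Moore homology. Build up $\{h\le c\}$ from it by adding the sets $\sigma_\rr\cap\{h\le c\}$ with $h_\sigma(\rr)>c$, in increasing order of dimension. Each is open in the union so far, and has no Borel--Moore homology by Lemma~\ref{lem:cells}(3).
\end{proof}

By (2), the cellular chain complex is the same for all $\rr\in Q$. The volumes of the cells are bounded independently of $\rr$, by the Cauchy--Crofton formula. We will also use the fact that semialgebraic chains define currents and satisfy Stokes' formula; see \citet[Section~9.2]{KS}.

\subsection{Recurrences}\label{ss:rec}

Let $\ell_i(\rr)$ be the order of vanishing of $\zz^{-\rr}$ along $D_i$. It is a linear form with integer coefficients. Call $\rr\in\Z^d$ \emph{$k$-deep} if each $\ell_i(\rr)$ is either greater than $k$ or at most $0$. For such $\rr$ put
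$$Y=\Xb\setminus\bigcup_{\ell_i(\rr)\le0}D_i,\qquad Z=Y\setminus X .$$
If $k\ge m$, then $e^{h_\rr}$ extends continuously to $Y$ and vanishes exactly on $Z$. Fix a norm on the finite-dimensional space $\E_k=H^0(\Xb,\Omega^n(\log D)(kD))$. For $\eta\in\E_k$ the form $\zz^{-\rr}\eta$ is holomorphic on $Y$. Integration over relative cycles defines its class
$$[\eta]_\rr\in H^n(Y,Z).$$

Let $\sv=(s_1,\ldots,s_d)$ be indeterminates. For a divisor $T=\sum t_iD_i$, consider the complex of Zariski sheaves
$$\K(T)=\Omega^\bullet(\log D)(T)\otimes\C[\sv],\qquad \nabla=d-\sum_j s_j\frac{dz_j}{z_j}\wedge ,$$
and put $\K_k=\K(kD)$. If $D_i=\{x_1=0\}$ in local coordinates and $\iota$ is contraction with $x_1\partial/\partial x_1$, then Cartan's formula gives
\begin{equation}\label{eq:cartan}
\nabla\iota+\iota\nabla=\ell_i(\sv)-t_i\qquad\text{on } \K(T)/\K(T-D_i).
\end{equation}

We use the comparison theorem of Grothendieck and Deligne in its relative form; see \citet{Del} and \citet[Section~3]{BD}. Suppose that $t_i=-1$ for the components of $Z$ and $t_i=0$ for the others. The theorem says that on $Y$ the analytic complex $(\Omega^\bullet(\log D)(T),d)$ resolves the extension by zero of the constant sheaf of $X$, and that restriction to $Y$ identifies its hypercohomology on $\Xb$ with $H^*(Y,Z)$. By \eqref{eq:cartan} with $\sv=0$, the same holds whenever $t_i<0$ precisely for the components of $Z$. Multiplication by $\zz^{-\rr}$ turns $\K_k|_{\sv=\rr}$ into such a complex, with $t_i=k-\ell_i(\rr)$. So for $k$-deep $\rr$ we have an isomorphism
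\begin{equation}\label{eq:comp}
\HH^n(\Xb,\K_k|_{\sv=\rr})\cong H^n(Y,Z),
\end{equation}
which sends $\eta\in\E_k$ to $[\eta]_\rr$.

A \emph{wall polynomial} is a product of nonzero polynomials in $\Z[\sv]$ of degree at most $1$. Let $\RR$ be the Noetherian ring obtained from $\C[\sv]$ by inverting all wall polynomials. By \eqref{eq:cartan}, the inclusions $\K_0\subset\K_1\subset\cdots$ become quasi-isomorphisms over $\RR$. Since $X$ is affine, passing to the limit gives
$$\M^j:=\RR\otimes H^j\bigl(\Omega^\bullet(X)[\sv],\nabla\bigr)=\RR\otimes\HH^j(\Xb,\K_k)\qquad(k\ge0).$$
The right side shows that $\M^j$ is finitely generated over $\RR$. The left side shows that $\Z^d$ acts on it semilinearly, by $(\tau^\vv\eta)(\sv)=\zz^{-\vv}\eta(\sv+\vv)$.

Any finitely generated $\RR$-module with a semilinear action of $q\Z^d$ is projective. To see this, note that its Fitting ideals are invariant under translation by $q\Z^d$. A nonzero polynomial of least degree in such an ideal has vanishing differences, so it is constant. Each Fitting ideal is therefore $0$ or $\RR$, which implies projectivity.

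Let $\NN_q\subset\M^n$ be generated by the forms $\zz^{-\vv}\omega$ with $\vv\in q\Z^d$. The quotient $\M^n/\NN_q$ is projective, so $\NN_q$ is a direct summand. We fix $q\ge1$ so that the rank of $\NN_q$ is as small as possible. We also fix a finite set $V\subset q\Z^d$ containing $0$ such that the forms $\zz^{-\vv}\omega$ with $\vv\in V$ generate $\NN_q$. This is the set $V$ of Theorem~\ref{th:main} for the blocks of dimension $d$.

\begin{lemma}\label{lem:rec}
Let $k$ be sufficiently large. Apart from points on finitely many rational hyperplanes, $\Z^d$ is a finite union of blocks $P$, each contained in a coset of $q\Z^d$ and of positive density in it, on which the following hold.
\begin{enumerate}
\item Every $\rr$ is $k$-deep, and $(Y,Z)$ does not depend on $\rr$.
\item The span $N\subset H^n(Y,Z)$ of the classes $[\zz^{-\vv}\omega]_\rr$, $\vv\in V$, does not depend on $\rr$.
\item If $\eta\in\E_k$ and $[\eta]_\rr\in N$, then $[\eta]_\rr=\sum_{\vv\in V}c_\vv[\zz^{-\vv}\omega]_\rr$ with $|c_\vv|\le\nr^C\|\eta\|$.
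\end{enumerate}
\end{lemma}

\begin{proof}
Let $V'$ consist of the vectors $\vv$ and $\vv\pm q\mathbf e_j$ with $\vv\in V$, and take $k$ so large that $\zz^{-\vv}\omega\in\E_k$ for $\vv\in V'$. The facts just proved over $\RR$ involve only finitely many denominators. Hence there is a wall polynomial $b$ such that, over $\C[\sv,1/b]$, all the modules $\HH^j(\Xb,\K_k)$ are projective and
$$\HH^n(\Xb,\K_k)[1/b]=\NN\oplus\NN' .$$
Here $\NN$ is generated by the $\zz^{-\vv}\omega$ with $\vv\in V$, and contains those with $\vv\in V'$. The hypercohomology is computed by a bounded \v Cech complex of free modules. Its cohomology is projective, so it commutes with specialization at any $\rr$ with $b(\rr)\ne0$. If $\rr$ is also $k$-deep, then \eqref{eq:comp} gives a splitting $H^n(Y,Z)=N_\rr\oplus N'_\rr$, where $N_\rr$ is the span in (2).

Remove from $\R^d$ the zero set of $b$, and the hyperplanes $\ell_i=j$ with $0\le j\le k$ and $\ell_i\not\equiv0$. Property (1) holds in each remaining chamber. If $\rr$ and $\rr+q\mathbf e_j$ lie in the same chamber, then $N_\rr$ and $N_{\rr+q\mathbf e_j}$ contain each other, by the choice of $V'$. Now move each wall of each chamber inward by a fixed large amount. Two points of the smaller polyhedron that are congruent modulo $q$ can be joined inside the original chamber by steps $\pm q\mathbf e_j$, following the segment between them. This gives (2). The lattice points lost in shrinking lie on finitely many rational hyperplanes. So do the lattice points of any polyhedron whose recession cone has empty interior. The remaining polyhedra meet each coset of $q\Z^d$ in a block.

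For (3), write each member of a basis of $\E_k$ as $\sum c_\vv(\sv)\zz^{-\vv}\omega+\eta'$ with $c_\vv\in\C[\sv,1/b]$ and $\eta'\in\NN'$, and extend linearly. If $[\eta]_\rr\in N_\rr$, then the component in $N'_\rr$ is zero. The bound follows from $|b(\rr)|\ge1$.
\end{proof}

\subsection{From cycles to forms}

A Borel--Moore $n$-cycle $\beta$ of $X$ whose support is closed in $Y$ has a Poincar\'e dual class in $H^n(Y,Z)$. The next lemma says that if the cycle lies high, then this class is represented by a small algebraic form. We write $|\beta|$ for the mass of $\beta$, that is, its volume counted with the absolute values of the multiplicities.

\begin{lemma}\label{lem:hodge}
Let $k$ be sufficiently large and let $\rr$ be $k$-deep. If $\beta$ is a semialgebraic Borel--Moore $n$-cycle supported in $\{h_\rr\ge c\}$, then its class is $[\eta]_\rr$ for some $\eta\in\E_k$ with
$$\|\eta\|\le C\nr^ne^{-c}|\beta| .$$
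Neither $C$ nor the threshold for $k$ depends on $\rr$, $c$ or $\beta$.
\end{lemma}

\begin{proof}
Let $\mathcal C_j^{p,l}$ be the space of currents of type $(0,l)$ on $\Xb$ with values in $\Omega^p(\log D)(jD)$. With the differential $\nabla_\rr=\bar\partial+\nabla'_\rr$, where $\nabla'_\rr=\partial-\rr\cdot d\log\zz\wedge$, these spaces form the Dolbeault resolution of $\K_j|_{\sv=\rr}$. There are natural maps of complexes $\mathcal C_j\to\mathcal C_{j+1}$. In local frames they multiply the coefficients by a local equation $x$ of $D$.

On $X$ the current $u=\zz^\rr\beta$ satisfies $\nabla_\rr u=0$. On its support $|\zz^\rr|\le e^{-c}\delta^{-m}\le Ce^{-c}|x|^{-m}$. So its extension by zero is an element of $\mathcal C_m$ whose coefficients are measures of mass at most $Ce^{-c}|\beta|$. The coefficients of $\nabla_\rr u$ are distributions of order at most $1$ supported on $D$, and these are annihilated by $x^2$. Thus $u$ is closed in $\mathcal C_{m+2}$. Its norm in the Sobolev space $W^{-n-1,2}$ is at most $Ce^{-c}|\beta|$.

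For $l\ge1$ the spaces $H^l(\Xb,\Omega^p(\log D)(jD))$ are finite dimensional, and their direct limit in $j$ is $H^l(X,\Omega^p)=0$. Hence for each $j$ there is a $j'$ such that all these spaces map to zero when $j$ is raised to $j'$. Suppose that $u$ is closed in $\mathcal C_j$ and that its components of type $(n-l',l')$ vanish for $l'>l$, where $l\ge1$. Then $\bar\partial u^{n-l,l}=0$, so $u^{n-l,l}$ is $\bar\partial$-exact in $\mathcal C_{j'}$. Let $G$ be the Green operator for fixed Hermitian metrics, and put $v=\bar\partial^*Gu^{n-l,l}$. Then $\bar\partial v=u^{n-l,l}$, and the norm of $v$ in $W^{-n,2}$ is at most $C$ times the norm of $u$ in $W^{-n-1,2}$. Replace $u$ by $u-\nabla_\rr v$. This lowers $l$ and multiplies the bound on the norm by at most $C\nr$.

After $n$ steps we reach a closed current $\eta$ of type $(n,0)$ in $\mathcal C_{k_0}$, where $k_0$ depends only on $\Xb$, $D$ and $m$. This current is holomorphic, so $\eta\in\E_{k_0}\subset\E_k$ for $k\ge k_0$. It satisfies the stated bound because all norms on $\E_{k_0}$ are equivalent.

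Finally, multiply by $\zz^{-\rr}$ and restrict to $Y$. We find that $\beta$ and $\zz^{-\rr}\eta$ are cohomologous in the Dolbeault resolution of $\Omega^\bullet(\log D)(T)|_Y$, where $t_i=k-\ell_i(\rr)$. This is a fine resolution of the extension by zero of the constant sheaf of $X$. The currents that vanish near $Z$ form a subcomplex which is another such resolution, and in it $\beta$ represents its Poincar\'e dual. The two classes in $H^n(Y,Z)$ therefore agree.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

Fix $k\ge m$ large enough for Lemmas~\ref{lem:rec} and~\ref{lem:hodge}, and let $P$ be one of the blocks of Lemma~\ref{lem:rec}. Let $W\subset H_n(Y,Z)$ be the annihilator of $N$. The value of $[\zz^{-\vv}\omega]_\rr$ on $\gamma$ is $a_{\rr+\vv}$. So $\ab_\rr$ vanishes everywhere on $P$ if $\gamma\in W$, and nowhere otherwise. In the first case the empty sum is the required formula. We assume the second.

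\emph{Step 1: lower the cycle.} For $\rr\in P$ and $c\in\R$, the set $U=Z\cup\{h_\rr<c\}$ is open in $Y$. Let $I(\rr,c)$ be the image of $H_n(U,Z)$ in $H_n(Y,Z)$. We claim that there is a constant $C_0$ such that
\begin{equation}\label{eq:lower}
\gamma\in W+I(\rr,c)\qquad\text{when } e^c=\nr^{C_0}\ab_\rr .
\end{equation}

Suppose that $\gamma\notin W+I(\rr,c)$. Then some class in $N$ annihilates $I(\rr,c)$ and takes the value $1$ on $\gamma$. This class restricts to zero in $H^n(U,Z)$. It therefore comes from
$$H^n(Y,U)\cong H_n^{BM}(\{h_\rr\ge c\}).$$
By Lemma~\ref{lem:complex}, applied to $-h_\rr$, it is the class of a cellular cycle $\beta$ on the subcomplex of cells contained in $\{h_\rr\ge c\}$. There are finitely many parts $Q$ and finitely many subcomplexes. For each such pair, Lemma~\ref{lem:complex}(2) shows that the class in $H^n(Y,Z)$ of a cellular cycle does not depend on $\rr\in Q$. We may therefore choose the coefficients of $\beta$ once for each pair, and then $|\beta|\le C$.

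By Lemmas~\ref{lem:hodge} and~\ref{lem:rec}(3), the class of $\beta$ is $\sum c_\vv[\zz^{-\vv}\omega]_\rr$ with $|c_\vv|\le\nr^Ce^{-c}$. Evaluating on $\gamma$ gives $1\le\nr^Ce^{-c}\ab_\rr$. This is false for the value of $c$ in \eqref{eq:lower} once $C_0$ is large, which proves the claim.

\emph{Step 2: choose the lowered cycle from finitely many families.} Represent $\gamma$ and a basis $\gamma_1,\gamma_2,\ldots$ of $W$ by simplicial relative cycles, in a semialgebraic triangulation of a compact subset of $Y$ compatible with $Z$. Apply Lemma~\ref{lem:complex} to $h_\rr$, taking for $\mathcal S$ the open simplices that lie in $X$. After deleting $Z$, the $\gamma_i$ and $\gamma$ are cellular cycles whose coefficients are constant on each part $Q$.

Let $\rr\in P\cap Q$, and let $c$ be as in \eqref{eq:lower}. Some combination $\gamma+\sum t_i\gamma_i$ is homologous in $(Y,Z)$ to a relative cycle in $(U,Z)$. The homology has compact support in $Y$, so $h_\rr\le c_1$ on it for some $c_1\ge c$. Delete $Z$, and apply Lemma~\ref{lem:complex}(3) at the levels $c$ and $c_1$. We obtain an equation of cellular chains
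\begin{equation}\label{eq:chain}
\Gamma=\gamma+\sum t_i\gamma_i+\partial\Delta,
\end{equation}
in which the cells of $\Delta$ have $h_\sigma<\infty$ and the cells of $\Gamma$ have $h_\sigma(\rr)\le c$.

Divide $P\cap Q$ into regions according to the order, with ties, of the finite numbers $h_\sigma(\rr)$. The linear system \eqref{eq:chain} does not depend on $\rr$. On each nonempty region choose one solution, with $\Delta$ supported on cells of finite height, for which $\Gamma$ is supported on the shortest possible initial segment of the order. Then $\Gamma$ has constant coefficients on the region, and each of its cells satisfies
\begin{equation}\label{eq:top}
e^{h_\sigma(\rr)}\le\nr^{C_0}\ab_\rr
\end{equation}
at every point of the region.

\emph{Step 3: integrate.} By \eqref{eq:size}, the form $\zz^{-\rr}\omega$ is $O(\delta^2)$ on all the cells in \eqref{eq:chain}, for each fixed $\rr$. Let $\chi_\ee$ be a smooth function that vanishes where $\delta\le\ee$, equals $1$ where $\delta\ge3\ee$, and has gradient $O(1/\ee)$. Then
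$$\int_{\partial\Delta}\chi_\ee\,\zz^{-\rr}\omega=\int_\Delta d\chi_\ee\wedge\zz^{-\rr}\omega=O(\ee),$$
so the integral of $\zz^{-\rr}\omega$ over $\partial\Delta$ is zero. The integrals over the $\gamma_i$ vanish because $[\omega]_\rr\in N$. Hence $a_\rr=\int_\Gamma\zz^{-\rr}\omega$.

Parametrize each cell $\sigma$ of $\Gamma$ by its coordinate projection, whose inverse is $C^1$ outside a set of smaller dimension. The integral over the cell becomes an absolutely convergent integral
$$\int_{S_\rr}\ze(\rr,y)^{-\rr}A(\rr,y)\,dy,$$
with $S$, $\ze$ and $A$ semialgebraic and $S_\rr$ bounded. By \eqref{eq:size}, we have $|\ze|^{-\rr}\le M(\rr):=e^{h_\sigma(\rr)}$ for all real $\rr\in Q$. Theorem~\ref{th:int} below expresses this integral in the form \eqref{eq:weak} with $|\ze_j^{-\rr}|\le M(\rr)$, after a further semialgebraic subdivision of the region. Now \eqref{eq:top} gives \eqref{eq:sharp}. \qed

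\section{Some oscillating integrals}\label{ss:osc}

Fix a positive function $M(\rr)$. In this section a \emph{term} is a function $\ze^{-\rr}A$ on a semialgebraic set $S\subset\R^d\times\R^N$ with bounded fibers, extended by zero outside $S$. We require that $\ze:S\to(\C^*)^d$ be semialgebraic, that $A\in\A$, and that $|\ze|^{-\rr}\le M(\rr)$ on $S$. The data are defined for real $\rr$, but identities between terms are asserted only for $\rr\in\Z^d$.

\begin{theorem}\label{th:int}
Let $f$ be a finite sum of terms on $\R^d\times\R^N$. There is a finite sum of terms on $\R^d$ that equals $\int f(\rr,y)\,dy$ at every $\rr\in\Z^d$ for which $f(\rr,\cdot)$ is integrable.
\end{theorem}

By Fubini's theorem it is enough to integrate over the last variable, obtaining a sum of terms that equals the integral wherever it converges absolutely. We denote the last variable by $y$ and the others, including $\rr$, by $x$. On a band of Theorem~\ref{th:prep} we also write $y$ for the new coordinate, and we absorb the Jacobian in $A$. The plan is to remove the dependence on $y$ first from the modulus of $\ze$ and then from its argument.

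\begin{lemma}\label{lem:exp}
\textup{(i)} If $f\in\A_0$ is real and $f\asymp\Lambda$ for a positive semialgebraic function $\Lambda$, then $e^{-f}\in\B$.

\textup{(ii)} If $t\in\B$ takes values in $(0,1/2]$ and $\ell\ge0$ is semialgebraic, then $t^\ell$ agrees with a member of $\B$ wherever $\ell$ is an integer.
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{lem:div}, $\xi=f/\Lambda$ is in $\B$. Substitute it and $v=1/(1+\Lambda)$ in $\exp(-\xi(1-v)/v)$, which is smooth for $\xi>0$ and $0\le v\le1$.

(ii) Let $\chi$ be smooth, with support in $(-1/2,1/2)$ and $\chi(0)=1$. Each derivative of the function $\sum_{j\ge0}\chi(1/v-1-j)\,t^j$ is $O(v^{-C}2^{-1/v})$ for $0\le t\le 1/2$. The function is therefore smooth on $[0,1/2]\times[0,1]$. Substitute $v=1/(1+\ell)$.
\end{proof}

\begin{lemma}\label{lem:modulus}
Every term is a finite sum of terms in which $|\ze|$ does not depend on $y$.
\end{lemma}

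\begin{proof}
Let $h=-\rr\cdot\log|\ze|$. Prepare the $|\zeta_i|$ and the semialgebraic function $\partial h/\partial y$, taken to be zero where it is undefined. On a graph there is nothing to prove. On a band,
$$|\zeta_i|=c_i(x)y^{\mu_i}U_i,\qquad y\frac{\partial h}{\partial y}=\lambda(x)y^\nu U,$$
with $U_i\asymp U\asymp1$. We may assume that $\lambda$ has constant sign. If $\lambda=0$, replace $|\ze|$ by its value at the midpoint of the fiber.

Otherwise let $y_*$ be the endpoint toward which $h$ increases, and let $h_*\le\log M(\rr)$ be the limit of $h$ there. Put $f=h_*-h$. We will show that $h_*=-\rr\cdot\log\ze_*$ with $\ze_*(x)$ positive and semialgebraic, and that $e^{-f}$ agrees with a member of $\B$ for integer $\rr$. The lemma follows on replacing $\zeta_i$ by $\zeta_{*i}\zeta_i/|\zeta_i|$ and $A$ by $e^{-f}A$.

Suppose first that $y_*=0$. Since $h_*$ is finite, we have $\sum r_i\mu_i=0$ and $\nu>0$. Take $\zeta_{*i}=\lim y^{-\mu_i}|\zeta_i|$. Then $f=\sum r_i\log(y^{-\mu_i}|\zeta_i|/\zeta_{*i})$ is in $\A_0$, and $f\asymp|\lambda|y^\nu$ by integration. Lemma~\ref{lem:exp}(i) applies.

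Now suppose that $y_*>0$. Let $\ze_*$ be the limit of $|\ze|$ at $y_*$, and let $\kappa=\max(y/y_*,y_*/y)$. Then
$$f=\ell\log\kappa+\psi,\qquad \ell=\pm\sum r_i\mu_i,\quad\psi\in\A_0 ,$$
and $\ell$ is an integer when $\rr$ is. Let $\kappa_0$ be a large constant. Where $\kappa\le\kappa_0$ we have $f\in\A_0$ and $f\asymp|\lambda|y^\nu(\kappa-1)$, so Lemma~\ref{lem:exp}(i) applies again.

Put $\Lambda=|\lambda|\max(y^\nu,y_*^\nu)$. Where $\kappa\ge2$, integration gives $f\asymp\Lambda\log\kappa$ if $\nu=0$, and $f\asymp\Lambda$ if $\nu\ne0$. In either case $|\psi|\le C(\Lambda+|\ell|)\log\kappa$, and Lemma~\ref{lem:div} improves this to
\begin{equation}\label{eq:psi}
|\psi|\le C(\Lambda+|\ell|).
\end{equation}
These constants do not depend on $\kappa_0$. From now on let $\kappa\ge\kappa_0$.

If $\nu=0$, then $\ell+\psi/\log\kappa\asymp\Lambda$, and for large $\kappa_0$ it follows from \eqref{eq:psi} that $\ell\asymp\Lambda$. Hence $\psi/\ell$ is bounded and so lies in $\B$. We have $e^{-f}=t^\ell$ with $t=\kappa^{-1}e^{-\psi/\ell}\le1/2$, and Lemma~\ref{lem:exp}(ii) applies.

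If $\nu\ne0$, then \eqref{eq:psi} gives $|\ell|/\Lambda\le C/\log\kappa$ for large $\kappa_0$. The supremum of $|\ell|/\Lambda$ over $\{\kappa\ge\tau\}$ is thus a semialgebraic function of $\tau$ that tends to zero. It is therefore $O(\tau^{-2\rho})$ for some rational $\rho>0$, so that $|\ell|\kappa^\rho\le C\kappa^{-\rho}\Lambda$. After increasing $\kappa_0$, the function $f_1=\psi-|\ell|\kappa^\rho\in\A_0$ satisfies $f_1\asymp\Lambda$, and
$$e^{-f}=e^{-f_1}\,t^{|\ell|},\qquad t=\kappa^{-\sgn\ell}\exp(-\kappa^\rho)\le1/2 .$$
For each sign of $\ell$, the function $t$ is a smooth function of $\kappa^{-\rho}\in[0,1]$. The two parts of Lemma~\ref{lem:exp} finish the proof.
\end{proof}

\begin{lemma}\label{lem:phase}
A term in which $|\ze|$ does not depend on $y$ can be written as $f_1+f_2$. Here $f_1$ is a finite sum of terms in which $\ze$ does not depend on $y$, the function $f_2$ is integrable in $y$, and $\int f_2\,dy$ is a finite sum of terms.
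\end{lemma}

\begin{proof}
Let $\theta=-\rr\cdot\Arg\ze$, so that $\theta\in\A_0$ and $\ze^{-\rr}=|\ze|^{-\rr}e^{i\theta}$. Prepare the real and imaginary parts of $\ze$, the ingredients of $A$, and the semialgebraic function $\partial\theta/\partial y$. On a band $\theta$ is smooth and bounded in $y$, and $y\,\partial\theta/\partial y=\lambda(x)y^\nu U$. After cutting the band and its base, we may assume that $\lambda$ has constant sign and that either $|\lambda|y^\nu\le1$ throughout or $|\lambda|y^\nu\ge1$ throughout.

In the first case let $\theta_0(x)$ be the value of $\theta$ at the midpoint $y_0$ of the fiber. Then $|\theta-\theta_0|\le C|\log(y/y_0)|$, so $\theta-\theta_0\in\B$ by Lemma~\ref{lem:div}. We absorb $e^{i(\theta-\theta_0)}$ in $A$ and replace $\ze$ by $\ze(x,y_0)$.

In the second case the lower endpoint of the fiber is positive, because $\theta$ is bounded. Put $\hbar=1/(|\lambda|y^\nu)\le1$. By \eqref{eq:prepared}, $yA$ is a sum of functions $c(x)y^\mu\mathsf P$, where $\mathsf P$ is a polynomial in $\xi=\log y$ whose coefficients are smooth in $w$, $s=y_-/y$ and $t=y/y_+$. Regard $\xi,w,s,t,\hbar$ as independent variables, extend $U$ to a positive smooth function of $(w,s,t)$, and set
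$$\mathsf D=\mu+\partial_\xi-s\partial_s+t\partial_t-\nu\hbar\partial_\hbar,\qquad \mathsf V=\frac{\hbar}{iU\sgn\lambda}.$$
For any function $\mathsf Q$ of these variables,
$$y\frac{\partial}{\partial y}\bigl(e^{i\theta}y^\mu\mathsf Q\bigr)=e^{i\theta}y^\mu(\mathsf D+\mathsf V^{-1})\mathsf Q .$$
The series $\sum_{j\ge0}(-\mathsf V\mathsf D)^j\mathsf V\mathsf P$ solves $(\mathsf D+\mathsf V^{-1})\mathsf Q=\mathsf P$ formally. Its $j$th summand is divisible by $\hbar^{j+1}$ and has bounded degree in $\xi$. By Borel's lemma the series is the Taylor series at $\hbar=0$ of a polynomial $\mathsf Q$ in $\xi$ with smooth coefficients. Thus
$$e^{i\theta}y^{\mu-1}\mathsf P=\frac{\partial}{\partial y}\bigl(e^{i\theta}y^\mu\mathsf Q\bigr)+e^{i\theta}y^{\mu-1}\mathsf R,$$
where the coefficients of $\mathsf R$ are smooth and vanish to infinite order at $\hbar=0$.

The derivative goes into $f_2$. Its integral is a difference of values at the two endpoints, and these give terms. For the remainder, let $y_0$ be an endpoint at which $|\lambda|y^\nu$ is least, and let $\theta_0\in\A_0$ be the limit of $\theta$ there. Then $v=\hbar(\theta-\theta_0)$ satisfies $|v|\le C|\log(y/y_0)|$, so $v\in\B$ by Lemma~\ref{lem:div}. Because $\mathsf R$ vanishes to infinite order, the coefficients of $e^{iv/\hbar}\mathsf R$ are smooth in $(v,w,s,t,\hbar)$ up to $\hbar=0$. The remainder is therefore $e^{i\theta_0}$ times a member of $\A$, and it goes into $f_1$.
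\end{proof}

\begin{lemma}\label{lem:push}
If $B$ is smooth and $p\in\N$, then
$$\int_\ee^1(\log t)^p\,B(w,\ee/t,t)\,\frac{dt}{t}$$
is a polynomial in $\log\ee$ whose coefficients are smooth in $w$ and in $\ee\in[0,1]$.
\end{lemma}

\begin{proof}
We suppress $w$. Let $\sum_jb_j(s)t^j$ be the Taylor series of $B(s,t)$ in $t$, and write $b_j(s)=\sum_{i\le j}b_{ij}s^i+s^{j+1}\tilde b_j(s)$. By Borel's lemma there are smooth functions $B_0(\ee)$ and $B_1(\ee,s)$ with Taylor series $\sum b_{jj}\ee^j$ and $\sum\tilde b_j(s)\ee^j$ in $\ee$. Define $B_2(\ee,t)$ like $B_1$, with $s$ and $t$ exchanged, and write
$$B(s,t)=B_0(st)+sB_1(st,s)+tB_2(st,t)+R(s,t).$$
In the coefficient of $t^j$, the first three summands contribute $b_{jj}s^j$, $s^{j+1}\tilde b_j(s)$ and $\sum_{i<j}b_{ij}s^i$. So $R$ vanishes to infinite order on $t=0$, and by symmetry on $s=0$. Every derivative of $R$ is then $O((st)^l)$ for every $l$. The same estimate, with $\ee$ in place of $st$, holds for every derivative of its contribution to the integral, which is therefore smooth.

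The contribution of $B_0$ is $-B_0(\ee)(\log\ee)^{p+1}/(p+1)$. That of $B_2$ is
$$\int_0^1(\log t)^pB_2(\ee,t)\,dt-\ee\int_0^1(\log\ee+\log t)^pB_2(\ee,\ee t)\,dt,$$
which has the required form. The substitution $s=\ee/t$ reduces the contribution of $B_1$ to integrals of the same kind.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:int}]
By Lemmas~\ref{lem:modulus} and~\ref{lem:phase}, we may assume that no $\ze$ depends on $y$. Prepare the ingredients of all the terms, together with the indicator functions of their domains, simultaneously. On a band put $t=y/y_+$ and $\ee=y_-/y_+$. By \eqref{eq:prepared}, the integrand is a sum of expressions
$$\ze(x)^{-\rr}c(x)\,t^\mu(\log t)^p\,B(w,\ee/t,t)\,\frac{dt}{t},\qquad c\in\A,$$
to be integrated over $\ee<t<1$.

Suppose that $\ee>0$. If $\mu\ge0$, absorb $t^\mu$ in $B$. If $\mu<0$, write $t^\mu=\ee^\mu(\ee/t)^{-\mu}$ and absorb the two factors in $c$ and $B$. Lemma~\ref{lem:push} then shows that the integral is a term.

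Suppose that $\ee\equiv0$. The separate integrals may diverge, so we take the finite part of each. This is the constant term in the expansion of $\int_\tau^1$ in powers of $\tau$ and $\log\tau$ as $\tau\to0$. Subtracting a Taylor polynomial from $B(w,0,t)$ shows that the finite part of $\int_0^1t^{\mu-1}(\log t)^pB(w,0,t)\,dt$ is smooth in $w$, so we again obtain terms. The finite part is linear and equals the integral when the latter converges. The sum of these terms is therefore the integral over the band wherever the whole integrand is integrable.
\end{proof}

\section{Classification of cases}\label{ss:classify}

Corollary~\ref{cor:uniform} gives a small relative error at every index for which $|a_\rr|$ is within a fixed power of $\nr$ of $\ab_\rr$. We now show that this happens at most indices in general, and at all indices in the positive case after a suitable splitting of the series.

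\begin{proof}[Proof of Theorem~\ref{th:density}]
Blocks of lower dimension are covered by the induction on $d$. So we take $q$ and $V$ from Section~\ref{ss:rec} and estimate the upper density in $\Z^d$ of
$$\mathcal Z_K=\{\rr:|a_\rr|<\nr^{-K}\ab_\rr\}.$$
Let $\rho$ be the rank of $\NN_q$, and put $S=q\{0,\ldots,\rho\}^d$. For an integer $t\ge1$ we have $\NN_{tq}\subset\NN_q$. By the choice of $q$, the two modules span the same vector space $E$ over $\C(\sv)$.

Let $E_j\subset E$ be the span of the forms $\zz^{-tq\vv}\omega$ with $\vv\in\N^d$ and $\sum v_i\le j$. Then $E_j=E_{j+1}$ for some $j\le\rho$. This subspace is stable under the semilinear bijections $\tau^{tq\mathbf e_i}$. Counting dimensions shows that it is stable under their inverses, so it equals $E$. Thus for each $\vv\in q\Z^d$ there are polynomials $p\ne0$ and $p_{\mathbf w}$ such that
$$p(\sv)\,\zz^{-\vv}\omega\equiv\sum_{\mathbf w\in tS}p_{\mathbf w}(\sv)\,\zz^{-\mathbf w}\omega\pmod{\nabla\,\Omega^{n-1}(X)[\sv]}.$$
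Set $\sv=\rr$, multiply by $\zz^{-\rr}$ and integrate over $\gamma$. This gives $p(\rr)a_{\rr+\vv}=\sum p_{\mathbf w}(\rr)a_{\rr+\mathbf w}$ for all $\rr\in\Z^d$. A nonzero polynomial is bounded away from zero outside a set of density zero. Applying this to each $\vv\in tS+V$, we find a constant $C_t$ such that
$$\max_{\mathbf w\in tS}\ab_{\rr+\mathbf w}\le\nr^{C_t}\max_{\mathbf w\in tS}|a_{\rr+\mathbf w}|$$
outside a set of density zero. Hence, if $K>C_t$, the points $\rr$ with $\rr+tS\subset\mathcal Z_K$ have density zero.

Let $\ee>0$. By the multidimensional Szemer\'edi theorem of \citet{FK}, there is an $l$ such that any subset of a lattice cube of side $l$ containing a proportion at least $\ee$ of its points contains a set $\rr+tS$ with $1\le t\le l$. Take $K>\max_{t\le l}C_t$ and tile $\Z^d$ by such cubes. The cubes in which $\mathcal Z_K$ has proportion at least $\ee$ have density zero. So the upper density of $\mathcal Z_K$ is at most $\ee$.
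\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:pos}]
Sort the walks by their first vertex, their last vertex and the exact set of edges that they use. By inclusion and exclusion, the generating function of each class is rational. It is enough to obtain \eqref{eq:weak} for each class, with $a_\rr$ in place of $\ab_\rr$ in \eqref{eq:sharp}. Indeed, the coefficients are nonnegative, so such formulae can be added on the intersections of the regions. Lemma~\ref{lem:rect} and the proof of Corollary~\ref{cor:uniform} then give the theorem.

Fix a class, and let its edges $e$ have weights $c_e\zz^{\vv_e}$. Its coefficients are $a_\rr=\sum_{\mathbf k}W(\mathbf k)$, where $W(\mathbf k)$ is the total coefficient of the walks that use each edge $e$ exactly $k_e$ times. The sum is over the integer vectors with all $k_e\ge1$ that satisfy $\sum k_e\vv_e=\rr$ and the balance equations at the vertices. In particular $|\mathbf k|\le C\nr$. By the BEST theorem on Eulerian trails, $W(\mathbf k)$ lies within a factor $\nr^{\pm C}$ of
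$$\prod_v d_v!\ \prod_e\frac{c_e^{k_e}}{k_e!},$$
where $d_v$ is the number of departures from the vertex $v$. A bounded change in $\mathbf k$ therefore changes $W(\mathbf k)$ by at most a power of $\nr$.

We use the sensitivity theorem of \citet{CGST}. It says that if two systems of linear inequalities with the same integer matrix both have integer solutions, and their right sides differ by a bounded amount, then every integer solution of one is within bounded distance of an integer solution of the other. Thus, if $a_\rr>0$ and $\vv$ is fixed, every $\mathbf k'$ contributing to $a_{\rr+\vv}$ is close to some $\mathbf k$ contributing to $a_\rr$, and each $\mathbf k$ is used a bounded number of times. Hence $\ab_\rr\le\nr^Ca_\rr$ wherever $a_\rr>0$.

The set where $a_\rr>0$ is a projection of the set of integer solutions of a linear system. It and its complement are therefore semilinear, and so are finite unions of regions. Use Theorem~\ref{th:main} on the first and the empty sum on the second.
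\end{proof}

\section{Further details and open questions}\label{ss:open}

Normal forms are not unique. In the examples the points $\ze_j(\rr)$ are critical points of $\zz^{-\rr}$ on strata of the singular variety. The points produced by our proof come from a cell decomposition, and we do not claim that they are critical. Can they always be chosen so? A related problem is to describe the transition functions more closely. We have shown only that they are smooth. One would expect that they can be taken to be solutions of linear differential or difference equations.

The proof is not effective. It uses the subspace $W$, which is defined by the vanishing of certain integrals, and it gives no useful bound on the number of regions. For positive transfer-matrix series it seems reasonable to ask for an algorithm that lists the regions and their scaling variables.

We used algebraicity both to compactify $X$ and to obtain finitely many cells. For a general meromorphic function one should expect finiteness only locally in the direction. A more promising extension is to exponentials of algebraic functions, or to all D-finite series. The first of these would require a version of Sections~\ref{ss:rec} and~4.3 for connections with irregular singularities.

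Finally, Szemer\'edi's theorem gives a very weak bound for the exceptional set in Corollary~\ref{cor:sml}. Does this set always have $O(N^{d-1+\ee})$ points in $[0,N]^d$?

\end{document}
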